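\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{palatino}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\pf}{{\em Proof: }}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\FF}{\mathcal F}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{HYDRODYNAMIC INSTABILITY OF CURL EIGENFIELDS IN ARBITRARY GEOMETRY}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 76E09, 37J55; Secondary: 35Q31, 57S15}
\keywords{hydrodynamic instability; Beltrami field; Reeb field; Seifert fibration}

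\begin{abstract}
For every smooth metric on the three-torus, every curl eigenfield is
linearly unstable in $L^2$. The growth is at least linear in time, and
this rate is optimal. We determine exactly which closed three-manifolds
have a stable eigenfield for some metric, and we prove exponential
instability for generic metrics on all closed oriented three-manifolds.
The corresponding generic statement for all steady Euler flows is false.
\end{abstract}

\maketitle

% ************************************************************************
\section{Introduction and statement of results}
% ************************************************************************

Steady flows of an ideal fluid in three dimensions are expected to be
unstable, with few exceptions. The difficulty is to say what the
exceptions are. Etnyre and Ghrist \cite{EG} approached this problem for
curl eigenfields by letting the Riemannian metric vary. They proved that
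for a generic $C^r$ metric on $T^3$, $2\le r<\infty$, each eigenfield is
linearly unstable in the energy norm. Cieliebak and Volkov
\cite[Cor.~1.5]{CV}, using a theorem of Hutchings and Taubes \cite{HT},
extended this to all closed three-manifolds other than lens spaces.
That is the strongest earlier result known to us. Both proofs look for a
hyperbolic zero or closed orbit. They give no information about a
prescribed metric, and they leave out the three-sphere.

We remove both restrictions. Call a closed oriented three-manifold
{\em exceptional} if it has a circle action without fixed points whose
orbits vanish in $H_1(M;\R)$. These are the Seifert manifolds with
oriented fibers and nonzero Euler number. They include $S^3$ and the
lens spaces, but no hyperbolic manifold and no manifold with odd first
Betti number. Let $S(t)$ denote the solution operator of the linearized
Euler equation on $L^2$.

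\medskip
{\bf Main Theorem:}
{\em Let $M$ be a closed oriented three-manifold.
\begin{enumerate}
\item If $M$ is not exceptional, then for every $C^2$ metric, every curl
eigenfield is linearly unstable. If $M$ is exceptional, then some smooth
metric has a linearly stable curl eigenfield.
\item For every smooth metric on $T^3$ and every curl eigenfield, there
is $c>0$ with $\norm{S(t)}\ge ct$ for all $t\ge0$. There is a flat metric
on $T^3$ with an eigenfield for which $\norm{S(t)}\le C(1+t)$.
\item On every $M$, exceptional or not, and for each $2\le r\le\infty$,
every curl eigenfield of a generic $C^r$ metric is exponentially unstable.
\end{enumerate}}
\medskip

Manifolds are connected, eigenvalues of curl are always nonzero, and
{\em generic} means residual. A {\em steady flow} is a $C^1$ vector field
$u$, tangent to the boundary if there is one, with
$\nabla_uu=-\nabla p$ and $\dv u=0$. The linearization at $u$ is
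\begin{equation}\label{eq_lin}
 \partial_tv+\nabla_uv+\nabla_vu=-\nabla q,\qquad \dv v=0 ,
\end{equation}
with $v$ also tangent to the boundary. As in \cite{EG}, $u$ is
{\em linearly stable} if every $L^2$ solution stays bounded for $t\ge0$.
By the uniform boundedness principle, this means that
$\sup_{t\ge0}\norm{S(t)}<\infty$. We call $u$ {\em exponentially unstable}
if $\norm{S(t)}\ge ce^{at}$ for some $a,c>0$ and all $t\ge0$.

By part (2), exponential instability does not hold for all metrics, even
on $T^3$. To dispense with genericity we therefore need a criterion that
detects arbitrarily slow growth. Let $\varphi_t$ be the flow of $u$.

\medskip
{\bf Instability Criterion:}
{\em For every steady flow on a compact oriented three-manifold and every $t$,
\[
 \norm{S(t)}\ \ge\ K(t):=\max_x\norm{D\varphi_{-t}(x)} .
\]}
\medskip

This is a fixed-time form of the estimate of Friedlander and Vishik
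\cite{FV1,FV2}, which bounds the exponential growth rate from below by
the Lyapunov exponents of $u$. The proof uses their short-wave method,
developed independently by Lifschitz and Hameiri \cite{LH}, who also
found algebraic growth of short waves in vortex rings \cite{LH2}.

The argument then runs as follows. By the Criterion, the flow maps of a
stable field are uniformly Lipschitz, so they generate a compact group.
For an eigenfield, a circle in this group shows that $M$ is exceptional.
On $T^3$ we obtain a rate by comparing the motion along one closed orbit
with the average motion of the fluid. This idea is modeled on
Polterovich's growth estimates for Hamiltonian diffeomorphisms
\cite{Pol}. For part (3), the ingredient missing from \cite{CV} is Irie's
closing lemma \cite{Irie}.

Section~\ref{sec_other} treats two further problems. Etnyre and Ghrist
asked for a version of their theorem in which the shape of a Euclidean
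domain is the parameter. For the usual zero-flux eigenvalue problem no
parameter is needed: every eigenfield on every domain is unstable
(Theorem~\ref{thm_domain}). One might also hope that for a generic metric
{\em all} nonzero steady flows are unstable. This is true for every
metric if $M$ has no circle action (Theorem~\ref{thm_group}), but it is
false in general. Every metric sufficiently near a flat one on $T^3$ has
a nonvanishing stable steady flow (Theorem~\ref{thm_stable}).

% ************************************************************************
\section{Stretching and instability}
% ************************************************************************

In this section $M$ is compact and oriented, possibly with boundary, and
$g$ is a $C^1$ metric with volume form $\mu$. We write $\bar f$ for the
mean of a function $f$.

% ------------------------------------------------------------------------
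\subsection{Curl eigenfields}
% ------------------------------------------------------------------------

Put $\alpha:=\iota_ug$, so that $d\alpha=\iota_{\curl u}\mu$. A
divergence-free field $u$ is steady exactly when $L_u\alpha$ is exact. In
that case $\varphi_t$ preserves both $\mu$ and $d\alpha$. A {\em curl
eigenfield} is a nonzero $C^1$ field, tangent to the boundary, with
$d\alpha=\lambda\iota_u\mu$ for a constant $\lambda\ne0$. It is steady,
since $\iota_ud\alpha=0$. If it has no zeros, then $\alpha$ is a contact
form with Reeb field $u/|u|^2$. On a closed manifold, Stokes' theorem gives
\begin{equation}\label{eq_flux}
 \int_M\eta(u)\,\mu=\frac1\lambda\int_M\eta\wedge d\alpha=0
 \qquad\text{for every closed 1-form }\eta .
\end{equation}

% ------------------------------------------------------------------------
\subsection{The linearized equation}
% ------------------------------------------------------------------------

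Let $\HH$ be the space of $L^2$ one-forms modulo differentials of $H^1$
functions. Its dual under
$\langle V,[\beta]\rangle:=\int\beta(V)\mu$ is the space $\VV$ of $L^2$
divergence-free fields tangent to the boundary. The metrics
$g_t:=\varphi_t^*g$ all have volume form $\mu$. The map
$V\mapsto[\iota_Vg_t]$ is an isomorphism $\VV\to\HH$; call its inverse
$G_t$. It is symmetric and norm-continuous in $t$, and
$\norm\gamma_t^2:=\langle G_t\gamma,\gamma\rangle$ is the square of the
quotient norm induced by $g_t$. Define
\[
 W:\VV\to\HH,\qquad WV:=[\iota_Vd\alpha].
\]
This operator is bounded and skew:
$\langle V,WV'\rangle=-\langle V',WV\rangle$.

Equation~(\ref{eq_lin}) says that
$\partial_t\iota_vg+L_u\iota_vg+\iota_vd\alpha$ is exact. Set
$\gamma(t):=[\varphi_t^*\iota_{v(t)}g]$. Then
$\varphi_t^*v=G_t\gamma$, and the invariance of $d\alpha$ gives
\begin{equation}\label{eq_ode}
 \dot\gamma=-WG_t\gamma,\qquad \norm{v(t)}_{L^2}=\norm{\gamma(t)}_t .
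\end{equation}
This linear equation has bounded coefficients, so it defines $S(t)$ on
all of $\VV$.

A Killing field is steady, and for it $G_t=G_0$. Since $W$ is skew,
$\norm{\gamma(t)}_0$ is then constant. We recover the elementary fact that
{\em Killing fields are linearly stable}. This applies to the Hopf field,
which is the subject of the closing question of \cite{EG}.

% ------------------------------------------------------------------------
\subsection{Proof of the Instability Criterion}
% ------------------------------------------------------------------------

We complexify, which does not change operator norms. Fix $t$, an interior
point $x_0$, and a covector $a\ne0$ at $x_0$. Two linear conditions leave
room for a covector $\xi\ne0$ with
\[
 \xi(\curl u(x_0))=0,\qquad \xi\perp a\ \text{ with respect to }g_t .
\]
Take coordinates centered at $x_0$ with $\mu(x_0)=dx$, and regard tensors
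at $x_0$ as constant in these coordinates. For a cutoff $\chi$ with
$\int\chi^2dx=1$, let
\[
 \psi_n:=n^{3/2}\chi(nx)\,e^{in^2\xi\cdot x}.
\]
Below, $o(1)$ is measured in $L^2$ as $n\to\infty$. Since
$d\psi_n/(in^2)=\psi_n\xi+o(1)$, we have $[\psi_n\xi]\to0$ in $\HH$.

Fix $s$. Let $a_s$ be the component of $a$ that is $g_s$-orthogonal to
$\xi$, and let $b_s$ be its $g_s$-dual vector. Then $\xi(b_s)=0$, so
$\iota_{b_s}\mu(x_0)=\xi\wedge a'$ for some covector $a'$. Define
$V_n\in\VV$ by $\iota_{V_n}\mu=d(\psi_na')/(in^2)$. By continuity of $\mu$
and $g_s$, we have $V_n=\psi_nb_s+o(1)$ and
$[\iota_{V_n}g_s]=[\psi_na]+o(1)$. Hence $\gamma_n:=[\psi_na]$ satisfies
\[
 G_s\gamma_n=\psi_nb_s+o(1),\qquad \norm{\gamma_n}_s\to|a_s|_{g_s}.
\]
Both $b_s$ and $\curl u(x_0)$ lie in the plane $\ker\xi$. So
$\iota_{b_s}d\alpha(x_0)=\mu(\curl u,b_s,\cdot)$ vanishes on that plane
and is a multiple of $\xi$. It follows that $WG_s\gamma_n\to0$ for each $s$.

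Let $U(t,s)$ be the propagator of (\ref{eq_ode}). By dominated convergence,
\[
 U(t,0)\gamma_n-\gamma_n=-\int_0^tU(t,s)\,WG_s\gamma_n\,ds\longrightarrow0 .
\]
Since $a_t=a$, we conclude that
\[
 \norm{S(t)}\ \ge\ \frac{|a_t|_{g_t}}{|a_0|_g}\ \ge\
 \frac{|a\circ D\varphi_t(x_0)^{-1}|_g}{|a|_g}.
\]
Take the supremum over $a$ and $x_0$.
\qed

% ------------------------------------------------------------------------
\subsection{Time averages}
% ------------------------------------------------------------------------

Volume preservation gives $K(t)\ge1$. In particular, a bound
$K(t)\ge ct-C$ implies $K(t)\ge c't$ for all $t\geq0$.

\begin{lem}\label{lem_drift}
Let $\beta$ be a $C^1$ one-form with $\iota_ud\beta=0$. For all $x$ and $t$,
\[
 \left|\int_0^t\beta(u)(\varphi_{-s}x)\,ds-t\,\overline{\beta(u)}\right|
 \le2\diam(M)\norm\beta_\infty K(t).
\]
\end{lem}
\pf
Call the integral $F(x)$. Its mean is $t\,\overline{\beta(u)}$. Cartan's
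formula gives $dF=\beta-\varphi_{-t}^*\beta$, so
$|dF|\le2\norm\beta_\infty K(t)$.
\qed

\begin{cor}\label{cor_zero}
If a curl eigenfield has a zero, degenerate or not, then $K(t)\ge ct$ for
some $c>0$.
\end{cor}
\pf
Take $\beta=\alpha$ and let $x$ be the zero.
\qed

% ************************************************************************
\section{Generic eigenfields}
% ************************************************************************

Here $M$ is closed. We use three published results.

\begin{itemize}
\item[(A)] For each finite $r\ge2$ and a generic $C^r$ metric, the nonzero
eigenvalues of the Hodge Laplacian on 1-forms are simple, and the
eigenforms have only nondegenerate zeros (Enciso and Peralta-Salas
\cite[Thm.~1.1]{EP}).
\item[(B)] Let $\alpha$ be a smooth contact form. For a $C^\infty$-generic
positive function $f$, the closed Reeb orbits of $f\alpha$ are
nondegenerate \cite[Prop.~6.1]{HWZ}, and their union is dense in $M$
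(Irie \cite{Irie}).
\item[(C)] If all closed orbits of a Reeb flow are nondegenerate and
elliptic, then there are exactly two embedded closed orbits (Hutchings
and Taubes \cite[Thm.~1.2]{HT}).
\end{itemize}

Two orbits are not dense. Thus (B) and (C) show that $f\alpha$ has a
hyperbolic closed Reeb orbit for some $f$ arbitrarily $C^\infty$-close to $1$.

\begin{thm}\label{thm_generic}
For $2\le r\le\infty$ and a generic $C^r$ metric on $M$, every curl
eigenfield has a nondegenerate zero or a hyperbolic closed orbit.
\end{thm}
\pf
List the eigenvalues of the Laplacian on coexact 1-forms as
$\lambda_1^2\le\lambda_2^2\le\cdots$. They depend continuously on the
metric. If $\lambda_k^2$ is simple, its eigenspace is spanned by the dual
of a curl eigenfield $u_k$. By Schauder estimates, the normalized field
$\pm u_k$ depends continuously in $C^1$ on $g\in C^2$.

Let $\mathcal O_k$ be the set of metrics for which $\lambda_k^2$ is simple
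and $u_k$ has a nondegenerate zero or a hyperbolic closed orbit. It is
open, and it suffices to show that it is dense.

The condition that $\lambda_k^2$ be simple and $u_k$ have only
nondegenerate zeros is $C^2$-open. By (A) it is dense in each finite
$C^r$ topology. Hence the smooth metrics satisfying it are dense in $C^r$
for every $r\le\infty$. Let $g$ be such a metric. If $u=u_k$ has a zero,
then $g\in\mathcal O_k$.

Otherwise $\alpha$ is a contact form. Choose $f$ close to $1$ such that
$\alpha':=f\alpha$ has a hyperbolic closed Reeb orbit, and define $u'$ by
$d\alpha'=\lambda\iota_{u'}\mu$. Then $u'$ is a positive rescaling of the
Reeb field of $\alpha'$. Define a metric $g'$ by requiring that
$\iota_{u'}g'=\alpha'$, that $g'$ be conformal to $g$ on $\ker\alpha$, and
that its volume form be $\mu$. Then $u'$ is a curl eigenfield of $g'$ with
eigenvalue $\lambda$, and $g'\to g$ in $C^\infty$ as $f\to1$. For $f$ near
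$1$, simplicity and continuity show that $\lambda^2$ is still the $k$th
eigenvalue. So $g'\in\mathcal O_k$.
\qed

% ************************************************************************
\section{Arbitrary metrics}
% ************************************************************************

In this section $M$ is again closed.

% ------------------------------------------------------------------------
\subsection{Circle actions}
% ------------------------------------------------------------------------

\begin{thm}\label{thm_group}
Let $u\ne0$ be a linearly stable steady flow of a $C^2$ metric on $M$.
Then $M$ has an effective smooth circle action. If $u$ is a curl
eigenfield, then $M$ is exceptional.
\end{thm}
\pf
By the Criterion, $K(t)$ is bounded for $t\ge0$. Since
$\det D\varphi_t=1$, we have $\norm{D\varphi_t}_\infty\le K(t)^2$. So the
maps $\varphi_t$, $t\in\R$, are uniformly Lipschitz. By the
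Arzel\`a--Ascoli theorem, their closure $\Gamma$ in the homeomorphism
group is compact. It is also connected, abelian and nontrivial.

A locally compact group acting effectively on a connected three-manifold
is a Lie group \cite{Par}. Hence $\Gamma$ is a torus, and
$\varphi_t=\exp(tX)$ for some $X$ in its Lie algebra. Every effective
continuous circle action on a closed three-manifold is conjugate to a
smooth one \cite{Ray}. Any circle in $\Gamma$ therefore proves the first
claim.

Now let $u$ be an eigenfield. It has no zeros, by
Corollary~\ref{cor_zero}, so $\varphi_\epsilon$ has no fixed points for
small $\epsilon>0$. The same holds for a nearby torsion element of
$\Gamma$. That element lies in a circle subgroup, which thus acts without
fixed points.

It remains to show that the orbits of this circle are null-homologous.
Fix $x\in M$ and a smooth map $f:M\to\R/\Z$. On the torus $\Gamma$ we can
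write $f(\sigma x)=\chi(\sigma)+h(\sigma)$ modulo $\Z$, where $\chi$ is a
character and $h$ is a continuous real function. Therefore
\[
 \int_0^tdf(u)(\varphi_{-s}x)\,ds=t\,d\chi(X)+O(1).
\]
The left side is bounded for $t\geq0$, by Lemma~\ref{lem_drift} and
(\ref{eq_flux}). Hence $d\chi(X)=0$, and $\chi=0$ because the flow is dense
in $\Gamma$. So $f$ has degree zero on the orbits of every circle
subgroup. The classes $[df]$ span $H^1(M;\R)$.
\qed

The converse comes from a standard construction.

\begin{lem}\label{lem_model}
Let $Z$ generate a smooth action of $\R/\Z$ on $M$ without fixed points.
There is an invariant metric $g_0$ with $|Z|=1$ and $\curl Z=\lambda Z$,
where $\lambda$ is a constant and $|\lambda|<1/10$. If the orbits vanish
in $H_1(M;\R)$, then $\lambda\ne0$.
\end{lem}
\pf
Start with an invariant metric $g_1$ for which $|Z|=1$, with dual form
$\alpha_1$ and volume form $\mu_1$. Basic forms compute the real
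cohomology of the quotient, a closed oriented surface. In degree two this
is generated by $\iota_Z\mu_1$. So
$d\alpha_1=\lambda_1\iota_Z\mu_1+d\beta$ with $\beta$ basic. Put
\[
 \alpha_0:=\alpha_1-\beta,\qquad g_0:=\alpha_0^2+N(g_1-\alpha_1^2)
\]
for a large constant $N$. The volume form is $\mu_0=N\mu_1$, so
$d\alpha_0=(\lambda_1/N)\iota_Z\mu_0$. If $\lambda_1=0$, then $\alpha_0$
is closed and has positive integral over each orbit.
\qed

On an exceptional manifold every invariant closed 1-form is basic. So
$b_1(M)$ equals the first Betti number of the quotient, which is even. In
particular, $T^3$ is not exceptional.

% ------------------------------------------------------------------------
\subsection{The 3-torus}
% ------------------------------------------------------------------------

\begin{thm}\label{thm_torus}
For every curl eigenfield of a smooth metric on $T^3=\R^3/\Z^3$, there is
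$c>0$ with $K(t)\ge ct$ for all $t\ge0$.
\end{thm}
\pf
By Corollary~\ref{cor_zero} we may assume that $u$ has no zeros. Every
Reeb flow on a closed three-manifold has a closed orbit \cite{Tau}, so $u$
has a closed orbit $O$. If $\int_Odx_i\ne0$ for some $i$, apply
Lemma~\ref{lem_drift} to $\beta=dx_i$ at a point of $O$. By
(\ref{eq_flux}), this gives the result.

Otherwise $O$ is contractible. Pass to a cover $M'=\R^3/n\Z^3$, which does
not change $K(t)$. For $n$ large, two lifts $O_1,O_2$ of $O$ lie inside
disjoint embedded balls $B_1,B_2$. Using a Seifert surface in $B_i$, choose
a smooth map $\theta_i:M'\setminus O_i\to\R/\Z$ which is zero outside $B_i$
and equals the meridional angle on a tubular neighborhood $D^2\times S^1$
of $O_i$. Then $|d\theta_i|\le C/\mathrm{dist}(\cdot,O_i)$, which is
integrable. Also $d\theta_i(u)$ is bounded, since $u$ is tangent to $O_i$.
All constants below are independent of $t$.

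On $M'\setminus O_1$ define
\[
 F:=\int_0^td\theta_1(u)\circ\varphi_{-s}\,ds ,\qquad\text{so that}\qquad
 F\equiv\theta_1-\theta_1\circ\varphi_{-t}\pmod\Z .
\]
This function vanishes on $O_2$. Since the flow preserves volume,
\begin{equation}\label{eq_dF}
 \norm{dF}_{L^1}\le CK(t).
\end{equation}
As $F$ is bounded and $O_1$ has codimension two, $F\in W^{1,1}(M')$.
Stokes' theorem on the complement of a thin tube around $O_1$ gives
\begin{equation}\label{eq_meanF}
 \int_{M'}F\mu=\frac t\lambda\int_{M'}d\theta_1\wedge d\alpha
 =\pm\frac t\lambda\int_{O_1}\alpha ,
\end{equation}
and the last integral is nonzero.

We claim that every meridian circle $m=\{|y|=r\}\times\{p\}$ of the tube
around $O_2$ contains a point where $|F|\le1/2$. Suppose instead that
$F>1/2$ on $m$; the case $F<-1/2$ is the same. Choose a regular value
$a\in(0,1/2)$ of $F$ on the disk bounded by $m$. The level set $\{F=a\}$
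separates the center of the disk from $m$. So it contains a closed curve
$\ell$ with $\int_\ell d\theta_2\ne0$. On $\ell$ we have $\theta_1=0$, and
hence $\theta_1\circ\varphi_{-t}=-a\ne0$. This forces
$\varphi_{-t}(\ell)\subset B_1$, where $d\theta_2=0$. But the curves
$\varphi_{-s}(\ell)$ avoid the invariant set $O_2$, so the integral of
$d\theta_2$ over them does not depend on $s$. This contradiction proves
the claim.

Consequently $|F|\le\frac12+\int_m|dF|$ on each $m$. Integrating over the
meridians that fill the shell $\Sigma=\{\frac12\le|y|\le1\}\times S^1$ gives
$\norm F_{L^1(\Sigma)}\le C(1+\norm{dF}_{L^1})$. The Poincar\'e inequality
gives $\norm{F-\bar F}_{L^1}\le C\norm{dF}_{L^1}$. Together with
(\ref{eq_dF}), these yield $|\bar F|\le CK(t)$. Now compare with
(\ref{eq_meanF}).
\qed

% ------------------------------------------------------------------------
\subsection{Optimality of the rate}
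% ------------------------------------------------------------------------

\begin{prop}\label{prop_sharp}
On the flat torus $\R^3/(\pi\Z\times\pi\Z\times2\pi\Z)$, the curl
eigenfield $u=(\cos z,\sin z,0)$ satisfies $\norm{S(t)}\le C(1+t)$ for
$t\ge0$.
\end{prop}

The Fourier modes in $(x,y)$ decouple, and we need a bound that is uniform
over them. Each nonzero wave vector has length $\kappa\ge2$. On
$L^2(\R/2\pi\Z)$, let $J_0$ be multiplication by $\cos z$, and put
\begin{gather*}
 \rho:=(\kappa^2-\partial_z^2)^{-1/2},\qquad A:=(1-\rho^2)^{1/2},\qquad
 J:=AJ_0A,\\
 R(\tau):=e^{-i\tau J}-e^{-i\tau J_0}.
\end{gather*}
Constants will be independent of $\kappa$ and $\tau$. The Fourier
multipliers $A^{\pm1}-1$ are bounded by $C\rho^2$, and $J_0$ shifts
frequencies by $\pm1$. Hence
\begin{equation}\label{eq_V}
 J-J_0=\rho V\rho,\qquad\norm V\le C,\qquad\norm\rho=1/\kappa .
\end{equation}

\begin{lem}\label{lem_kato}
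For all real $\tau$, we have $\norm{(\sin z)R(\tau)}\le C/\kappa$.
\end{lem}
\pf
Both $J_0$ and $J$ are self-adjoint with spectrum in $[-1,1]$. Put
$\sigma(x):=\kappa\sqrt{1-x^2}$. We must bound $\sigma(J_0)R$.

For nonreal $w$, the Fourier coefficients of $(\cos z-w)^{-1}$ are bounded
by $|1-w^2|^{-1/2}$. Also $\sum_m(\kappa^2+m^2)^{-1}\le C/\kappa$. So for
$|\mathrm{Re}\,w|<1$,
\[
 \norm{\rho(J_0-w)^{-1}\rho}\le C/\sigma(\mathrm{Re}\,w).
\]
By (\ref{eq_V}) and a Neumann series, there is a constant $C_0$ such that
a bound of the same form holds for $J$ whenever
$\sigma(\mathrm{Re}\,w)\ge C_0$.

Divide $[-1,1]$ into $I_0=\{\sigma<2C_0\}$ and
$I_j=\{2^jC_0\le\sigma<2^{j+1}C_0\}$, $j\ge1$. Let $P_j$ and $Q_j$ be the
corresponding spectral projections of $J_0$ and $J$. We use Kato's
smoothing theorem \cite[\S XIII.7]{RS}: if $H$ is self-adjoint and
$\norm{\rho(H-w)^{-1}\rho}\le N$ for all nonreal $w$ with real part in $I$,
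then
\[
 \int_\R\norm{\rho e^{-i\tau H}1_I(H)f}^2d\tau\le CN\norm f^2.
\]
Apply this to both sides of
$R=-i\int_0^\tau e^{-i(\tau-s)J_0}\rho V\rho\,e^{-isJ}ds$. For $j,l\ge1$ we
get $\norm{P_jRQ_l}\le C2^{-(j+l)/2}$, and so
\[
 \norm{\sigma(J_0)P_jRQ_l}\le C2^{(j-l)/2}.
\]
By Schur's test, the sum of these blocks over $j\ge2$ and $l\ge j-1$ is
bounded.

Next let $j\ge2$ and $Q:=\sum_{l\le j-2}Q_l$. We have
$\sigma(J_0)^2\ge4^jC_0^2$ on the range of $P_j$, and
$\sigma(J)^2\le4^{j-1}C_0^2$ on the range of $Q$. By (\ref{eq_V}),
\[
 \norm{\sigma(J_0)^2P_jQ-P_jQ\,\sigma(J)^2}\le\kappa^2\norm{J^2-J_0^2}\le C .
\]
Thus $\norm{P_jQ}\le C4^{-j}$. Since
$P_jRQ=P_jQe^{-i\tau J}-e^{-i\tau J_0}P_jQ$, it follows that
$\norm{\sigma(J_0)P_jRQ}\le C2^{-j}$, which is summable in $j$. Finally,
$\sigma(J_0)(P_0+P_1)R$ is bounded because $\norm R\le2$.
\qed

\medskip
{\em Proof of Proposition~\ref{prop_sharp}:}
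On the zero mode $v_3$ is constant and $v(t)=v(0)-tv_3\,\partial_zu$. For
any other mode, apply a screw motion of $\R^3$ preserving $u$ to make the
wave vector $(\kappa,0)$. Write
\[
 v=(-\partial_z\psi,\ b,\ i\kappa\psi)\,e^{i\kappa x},\qquad
 \zeta:=\rho^{-2}\psi,\qquad\tau:=\kappa t .
\]
The energy is proportional to $\norm{\rho\zeta}^2+\norm b^2$, and
(\ref{eq_lin}) becomes
\[
 \partial_\tau\zeta=-iJ_0(\zeta-\psi),\qquad\partial_\tau b=-iJ_0(b+\psi).
\]
Thus $\zeta=A^{-1}e^{-i\tau J}A\zeta_0$ and
$b+\zeta=e^{-i\tau J_0}(b_0+\zeta_0)$. Differentiating
$e^{i\tau\cos z}f$ in $z$ and taking adjoints shows that
$\norm{\rho e^{-i\tau J_0}\rho^{-1}}\le1+t$. It is therefore enough to bound
\[
 \zeta-e^{-i\tau J_0}\zeta_0=
 \big[A^{-1}RA+(A^{-1}-1)e^{-i\tau J_0}A+e^{-i\tau J_0}(A-1)\big]\zeta_0
\]
in $L^2$ by $C(1+t)\norm{\rho\zeta_0}$. The last two terms satisfy this
bound because $|A^{\pm1}-1|\le C\rho^2$. For the first, since
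$R(\tau)^*=R(-\tau)$, it suffices to prove that
\[
 \kappa\norm{R(\tau)}+\norm{\partial_zR(\tau)}\le C|\tau|/\kappa
 \qquad\text{for all real }\tau.
\]
We have $(\partial_\tau+iJ)R=-i\rho V\rho\,e^{-i\tau J_0}$ and $R(0)=0$,
which gives the bound on $\kappa\norm R$. Composing with $\partial_z$ on
the left,
\[
 (\partial_\tau+iJ)\,\partial_zR
 =iA(\sin z)A\,R-i\,\partial_z\rho V\rho\,e^{-i\tau J_0}.
\]
Here $A(\sin z)A=\sin z+O(\kappa^{-2})$ and $\norm{\partial_z\rho}\le1$. By
Lemma~\ref{lem_kato}, the right side has norm at most $C/\kappa$.
Integrate in $\tau$.
\qed

% ------------------------------------------------------------------------
\subsection{Proof of main theorem}
% ------------------------------------------------------------------------

The first half of (1) is Theorem~\ref{thm_group}. For the second half,
Lemma~\ref{lem_model} provides a curl eigenfield which is Killing, and
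hence stable. Part (2) follows from Theorem~\ref{thm_torus}, the
Criterion, and Proposition~\ref{prop_sharp}.

For (3), apply Theorem~\ref{thm_generic}. At a zero of an eigenfield,
$\nabla u$ is traceless, and it is symmetric because $\curl u$ vanishes
there. If the zero is nondegenerate, $\nabla u$ therefore has a negative
eigenvalue. Likewise, a hyperbolic closed orbit of a volume-preserving
flow has a multiplier of modulus less than one. In both cases $K(t)$ grows
exponentially, and the Criterion applies.
\qed

% ************************************************************************
\section{Other domains and other flows}
\label{sec_other}
% ************************************************************************

% ------------------------------------------------------------------------
\subsection{Domains with boundary}
% ------------------------------------------------------------------------

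When $\partial M\ne\emptyset$, say that $u$ has {\em zero flux} if
$\int\eta(u)\mu=0$ for every closed 1-form $\eta$. This is the side
condition in the standard self-adjoint realization of curl on a bounded
domain \cite{YG}. It is automatic if $b_1(M)=0$.

\begin{thm}\label{thm_domain}
Let $M$ be a compact oriented Riemannian three-manifold with nonempty
boundary, for example any smooth bounded domain in $\R^3$. Every curl
eigenfield with zero flux satisfies $\norm{S(t)}\ge ct$ for some $c>0$. If
some boundary component is not a torus, this holds whatever the flux.
\end{thm}
\pf
In the second case $u$ has a zero on the boundary, and
Corollary~\ref{cor_zero} applies. Suppose now that $u$ has zero flux. The
restriction of $\alpha$ to $\partial M$ is closed, since $u$ is tangent to
$\partial M$. For every closed 1-form $\eta$ on $M$,
\[
 \int_{\partial M}\eta\wedge\alpha=-\lambda\int_M\eta(u)\,\mu=0 .
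\]
By Poincar\'e--Lefschetz duality, the image of
$H^1(M;\R)\to H^1(\partial M;\R)$ is its own annihilator under the cup
product. So there is a closed $\eta$ such that $\beta:=\alpha-\eta$ is
exact on $\partial M$. The time integral of $\beta(u)$ along a boundary
orbit is then bounded, while $\overline{\beta(u)}=\overline{|u|^2}>0$.
Apply Lemma~\ref{lem_drift} and the Criterion.
\qed

% ------------------------------------------------------------------------
\subsection{Stable flows for open sets of metrics}
% ------------------------------------------------------------------------

\begin{thm}\label{thm_stable}
Let $M$ be closed and oriented, with a circle action without fixed points,
and let $k\ge2$. There is a nonempty $C^{k+4}$-open set of metrics, each
of which has a nonvanishing, linearly stable steady flow of class $C^k$.
For $M=T^3$ the set can be chosen to contain any given flat metric.
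\end{thm}

The flows we construct are periodic. Their stability is an instance of
Krein's central stability zone for periodic Hamiltonian systems
\cite{DK}, for which we give a direct proof.

\begin{lem}\label{lem_krein}
Let $u$ be a steady flow with $\varphi_1=\mathrm{id}$. If
$\frac12g\le g_t\le2g$ for all $t$ and $|\curl u|\le1/10$, then $u$ is
linearly stable.
\end{lem}
\pf
For a solution of (\ref{eq_ode}), put
\[
 V(t):=\int_t^{t+1}G_s\gamma(s)\,ds,\qquad q(t):=\langle V(t),\gamma(t)\rangle .
\]
Then $\gamma(t+1)-\gamma(t)=-WV(t)$. Since $G_{t+1}=G_t$, we get
$\dot V=-G_tWV$. As $G_t$ is symmetric and $W$ is skew,
\[
 \dot q=-\langle G_t\gamma,WV\rangle-\langle V,WG_t\gamma\rangle=0 .
\]
In the norm $\norm\cdot_0$ we have $\norm W\le1/10$, and the quadratic
form of $G_s$ lies between $1/2$ and $2$. So
$\norm{\gamma(s)-\gamma(t)}_0\le\delta\norm{\gamma(t)}_0$ for
$t\le s\le t+1$, where $\delta=e^{1/5}-1<1/4$. It follows that
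$q\ge(\frac12-2\delta)\norm{\gamma(t)}_0^2$. Hence $\gamma$ is bounded.
\qed

For existence we conjugate the circle action by an unknown diffeomorphism.
As in Ebin and Marsden \cite{EM}, working in Lagrangian variables avoids a
loss of derivatives. Equilibria with closed streamlines in Euclidean
domains go back to Lortz \cite{Lor}; see \cite{PS} for a recent
construction that also conjugates a periodic model.

\medskip
{\em Proof of Theorem~\ref{thm_stable}:}
Take $Z$, $g_0$ and $\lambda$ from Lemma~\ref{lem_model}. On a flat torus,
after rescaling, we may take $g_0$ to be the given metric and $Z$ a
parallel field. Let $\Pi$ be the identity minus the average over the
action. Call a tensor {\em oscillating} if $\Pi$ fixes it. On oscillating
tensors, $L_Z$ has an inverse which is bounded on each Sobolev space.

Put $n:=k+2$. For a small oscillating vector field $Y\in H^n$, let
$X:=L_Z^{-1}Y$ and $\Phi(x):=\exp_xX(x)$, using the exponential map of
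$g_0$. Then $\Phi$ is an $H^n$ diffeomorphism. Because the action is
isometric,
\[
 D\Phi(Z)=Z\circ\Phi+(D\exp_x)_{X}(Y),
\]
and this is also of class $H^n$. Define
\[
 \FF(g,Y):=\big(d\,\iota_Z\Phi^*\mu_g,\ \ \Pi\,d\,\iota_Z\Phi^*g\big).
\]
In charts, $\iota_Z\Phi^*\mu_g$ and $\iota_Z\Phi^*g$ are sums of terms
$f\,d\Phi^i\wedge d\Phi^j$ and $f\,d\Phi^i$. Each $f\in H^n$ is a
coefficient of $\mu_g$ or $g$ at $\Phi$, multiplied by a component of
$D\Phi(Z)$. The exterior derivative therefore involves no second
derivatives of $\Phi$. By the usual product and composition estimates,
$\FF$ is a $C^1$ map from a neighborhood of $(g_0,0)$ in
$C^{n+2}\times H^n$ to the pairs of oscillating closed $H^{n-1}$ forms of
degrees three and two. Also $\FF(g_0,0)=0$.

Identify such pairs with a function and a divergence-free field. We have
\[
 \iota_ZL_Xg_0=\iota_Yg_0+L_X\alpha_0,\qquad
 dL_X\alpha_0=\lambda\big((\dv X)\,\iota_Z\mu_0-\iota_Y\mu_0\big).
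\]
So the derivative of $\FF$ in $Y$ at $(g_0,0)$ is
\[
 Y\longmapsto\big(\dv Y,\ \ \curl Y-\lambda Y+\lambda(L_Z^{-1}\dv Y)Z\big).
\]
The first component determines the gradient part of $Y$. The derivative is
thus an isomorphism provided that $\curl-\lambda$ is an isomorphism
$H^n\to H^{n-1}$ on oscillating divergence-free fields. There $\curl$ is
self-adjoint with discrete spectrum, so we need only check injectivity.
Suppose that $\curl Y=\lambda Y$ for such a field. The form $L_Z\iota_Yg_0$
is coclosed and differs from $\iota_Zd\,\iota_Yg_0$ by an exact form. Hence
$\norm{L_ZY}_{L^2}\le|\lambda|\norm Y_{L^2}$. Wirtinger's inequality gives
$\norm{L_ZY}_{L^2}\ge2\pi\norm Y_{L^2}$, so $Y=0$.

By the implicit function theorem, $\FF(g,Y)=0$ has a solution for every
$g$ near $g_0$, with $Y\to0$ as $g\to g_0$. Put $h:=\Phi^*g$ and
$\alpha:=\iota_Zh$. The first equation says that $Z$ preserves the volume
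form of $h$. The second says that $\Pi\alpha$ is closed, so
$L_Z\alpha=L_Z\Pi\alpha=d\,\iota_Z\Pi\alpha$ is exact. Thus $Z$ is a steady
flow for $h$. As $g\to g_0$, we have $h\to g_0$ in $H^{n-1}\subset C^1$, so
Lemma~\ref{lem_krein} applies to $(h,Z)$. The field $u:=\Phi_*Z$ is then a
stable steady flow for $g$, of class $H^n\subset C^k$.
\qed

% ************************************************************************
\section{Conclusions and questions}
% ************************************************************************

The obstruction to instability of eigenfields is a circle action, but that
action need not consist of isometries. On an exceptional manifold, change
the metric of Lemma~\ref{lem_model} slightly on the planes $\ker\alpha_0$,
preserving area but not invariance. Then $Z$ remains a curl eigenfield and
is no longer Killing. It is still stable, by Lemma~\ref{lem_krein}.

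All of our results concern the linearized equation with $L^2$ data, and we
make no claim about nonlinear instability. Two linear questions also
remain open here. Theorem~\ref{thm_domain} does not cover eigenfields with
nonzero flux when every boundary component is a torus. Such fields can be
stable in curved geometry, as the Hopf field on an invariant solid torus
shows.

\begin{quest}
Can a curl eigenfield with nonzero flux on a solid torus in Euclidean
$\R^3$ be linearly stable?
\end{quest}

On exceptional manifolds we obtain only a residual set of metrics. The
proof of Theorem~\ref{thm_generic} gives an open dense set for any finite
number of eigenvalues.

\begin{quest}
Is there an open dense set of metrics on $S^3$ for which all curl
eigenfields are linearly unstable?
\end{quest}

\end{document}
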